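\documentclass[a4paper,12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{df}{Definition}[section]
\newtheorem{prop}[df]{Proposition}
\newtheorem{thm}[df]{Theorem}
\newtheorem{lem}[df]{Lemma}
\newtheorem{cor}[df]{Corollary}
\newtheorem{rmk}[df]{Remark}
\newtheorem{conj}{Conjecture}

\newcommand{\prf}{\noindent\textit{Proof}}
\newcommand{\cqfd}{\hfill$\square$\par\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\XZ}{X\backslash Z}
\newcommand{\scal}{\mathbf{s}}
\newcommand{\sbar}{\overline{\mathbf{s}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\vareps}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}

\title{\textbf{Degenerating K\"ahler metrics with constant scalar curvature: the formation of cusps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

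\begin{abstract}
Consider a sequence of K\"ahler metrics with constant scalar curvature on a compact manifold $X$, whose classes converge to a K\"ahler class. We assume no bound on the entropy, the Ricci curvature or the Sobolev constant. We prove that a subsequence converges smoothly on a dense Zariski open set, unless the volume densities tend to zero in measure; the latter never happens when $K_X$ is pseudo-effective. If the convergence does not extend to $X$, then volume is lost and the limit has a cusp, in the sense that its volume density lies in $L^1$ and in no $L^p$ with $p>1$. When $K_X$ is pseudo-effective, such limits occur at every K\"ahler class on the boundary of the set of classes carrying a metric with constant scalar curvature. This confirms, in all dimensions and without symmetry, part of a picture proposed by Donaldson and Sz\'ekelyhidi.
\end{abstract}

\begin{center}
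\rule{3cm}{0.25pt}
\end{center}

\section{Introduction}

The existence of K\"ahler metrics with constant scalar curvature (cscK metrics) on a compact manifold is now well understood in principle. X.X.~Chen and J.~Cheng \cite{cc1,cc2} deduced it from the coercivity of the K-energy, and coercivity has since been translated into algebraic terms \cite{bj,dz,tru}.

Much less is known about what becomes of the metrics when existence is lost. The estimates of \cite{cc1} start from a bound on the entropy of the volume form, and this is the very bound that fails. The expected answer comes from Donaldson's analysis of toric varieties \cite[\S7.2]{don} and from Sz\'ekelyhidi's thesis \cite{sze}. We paraphrase it as follows.

\begin{conj}[after Donaldson and Sz\'ekelyhidi]\label{conj}
When a K\"ahler class ceases to be stable, the canonical metrics break up into complete canonical metrics of finite volume on complements of divisors, possibly together with collapsed parts.
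\end{conj}

This can be observed on ruled surfaces, where the extremal metrics are explicit \cite{tf,sze}. It is one of the motivations for H.~Auvray's study of metrics of Poincar\'e type, which are modelled transversally to a divisor $\{z=0\}$ on $\frac{i\,dz\wedge d\bar z}{|z|^2\log^2|z|^2}$. He showed that a cscK metric of this type imposes a topological inequality \cite{auv1}, and forces the components of the divisor to carry cscK metrics \cite{auv2}; see \cite{aas} for the toric case. These theorems constrain a limit once it is known to exist and to be of Poincar\'e type.

The aim of this paper is to produce the limit, and to show that it must have a cusp. We detect cusps through the volume form. Let $(X,\omega_0)$ be a compact connected K\"ahler manifold of dimension $m\geq2$.

\begin{df}\label{df_cusp}
Let $Z\subsetneq X$ be an analytic subset. A K\"ahler metric $\varpi$ on $\XZ$ \emph{has a cusp} if its density $\varpi^m/\omega_0^m$ is integrable on $X$, and if there is a point of $Z$ in no neighbourhood of which this density is $L^p$ for any $p>1$.
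\end{df}

Metrics of Poincar\'e type have a cusp. Metrics with positive cone angles along a normal crossing divisor do not, and neither does any metric whose volume form is dominated by one with log terminal singularities.

We write $dd^c=i\partial\dbar$, we denote by $\varrho(\varpi)$ the Ricci form, and we set $\scal(\varpi)=\tr_{\varpi}\varrho(\varpi)$, which is half the Riemannian scalar curvature. Consider K\"ahler metrics $\varpi_j$ on $X$ such that
\begin{equation}\label{eq_seq}
[\varpi_j]\longrightarrow\alpha:=[\omega_0],\qquad \scal(\varpi_j)-\tr_{\varpi_j}\chi_j\ \text{ is constant for each }j,
\end{equation}
where the $\chi_j$ are closed semipositive $(1,1)$-forms converging in $C^\infty$. The main case is $\chi_j=0$; the forms $\chi_j$ allow us to cover Chen's continuity path as well.

\begin{thm}\label{thm_main}
After passing to a subsequence, one of the following holds.
\begin{itemize}
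\item[(i)] The $\varpi_j$ converge in $C^\infty(X)$ to a K\"ahler metric.
\item[(ii)] There is an analytic subset $Z\subsetneq X$ such that the $\varpi_j$ converge in $C^\infty_{loc}(\XZ)$ to a K\"ahler metric $\varpi_\infty$. This metric has a cusp, and
\[
0<\int_{\XZ}\varpi_\infty^m<\alpha^m .
\]
\item[(iii)] The densities $\varpi_j^m/\omega_0^m$ tend to $0$ in measure.
\end{itemize}
In cases (i) and (ii) the limit solves the limiting equation. In particular it is cscK if $\chi_j\to0$.
\end{thm}

Case (iii) occurs, for instance, when the Fubini--Study metric is pulled back by a diverging sequence of automorphisms. The next result shows that it is confined to manifolds whose canonical bundle is not pseudo-effective. It also gives a lower bound for the volume form at the cusp when $K_X$ is nef.

Write $\varpi_j=\omega_j+dd^c\varphi_j$, with $\omega_j\to\omega_0$ in $C^\infty$ and $\sup\varphi_j=0$. We may assume that $\varphi_j$ converges in $L^1$ to an $\omega_0$-plurisubharmonic ($\omega_0$-psh) function $\varphi_\infty$. Set
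\[
c_\infty=\sup\{a>0\,|\,e^{-a\varphi_\infty}\in L^1(X)\},\qquad \sbar=2\pi m\,\frac{c_1(X)\,\alpha^{m-1}}{\alpha^m}.
\]

\begin{thm}\label{thm_min}
(a) If $K_X$ is pseudo-effective, there is a quasi-psh function $\psi_0$ such that $\varpi_j^m\geq e^{\psi_0}\omega_0^m$ for all $j$. Hence case (iii) does not occur.

(b) Assume that $K_X$ is nef, that $\chi_j=0$, and that case (ii) holds. Then $c_\infty<\infty$, and for every $a\in(0,c_\infty)$ there is $C_a$ such that
\[
\varpi_\infty^m\geq C_a^{-1}e^{-a\varphi_\infty}\omega_0^m\ \text{ on }\XZ,
\qquad
\Big(a-\frac{\sbar}{m}\Big)^m\int_{\XZ}\varpi_\infty^m\geq\big(2\pi c_1(K_X)+a\alpha\big)^m .
\]
\end{thm}

For example, suppose in (b) that the generic Lelong number of $\varphi_\infty$ along a prime divisor $\{z=0\}$ computes $c_\infty$. Then the density of $\varpi_\infty$ is at least $C_\delta^{-1}|z|^{-2+\delta}$ for every $\delta>0$, so the cone angle along this divisor is zero.

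The general convergence theorems for cscK metrics that we know of, in dimension $m\geq2$, assume more. One group of results requires a bound on the entropy. This is the case of \cite{cc1}, and of its extensions to singular limits \cite{wliu,ptt,yliu}. A second group requires a bound on the Sobolev constant \cite{tv,cw}. For K\"ahler--Einstein metrics, where the Ricci curvature is controlled, degenerations of the complex structure are known to produce cusps \cite{tian2,ssw}. Theorem \ref{thm_main} is closest in spirit to the alternative of Brezis and Merle \cite{bm} in complex dimension one.

We do not prove all of Conjecture \ref{conj}. We do not show that $\varpi_\infty$ is complete, or that it has a cusp along every component of $Z$. Nor do we describe the part of the volume that is lost, which should live on a degeneration of $X$.

The proof rests on two observations. The first is that an \emph{arbitrarily small} positive amount of non-degenerate volume is enough to bound the logarithm of the volume density, from both sides, by a quasi-psh function. We obtain this bound from an envelope, in the manner of Guedj and Lu \cite{gl}, and from a count of Monge--Amp\`ere masses like those of \cite{ddl}. The quasi-psh function then serves as a weight in the integral estimates of Chen and Cheng, and $Z$ is one of its Lelong level sets. The second observation is that $\varpi_j^m$ dominates the volume form of an auxiliary metric whose Ricci curvature is bounded below. A loss of volume makes the diameter of that metric blow up, and this is incompatible with an $L^p$ density. Here we borrow from the diameter estimates of \cite{ggz,vu} the use of exponential integrability of distance functions.

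Part \ref{part_link} gives the applications. Part \ref{part_barrier} constructs the barrier and the auxiliary metric. In part \ref{part_prop} we state three key propositions, deduce the theorems from them, and then prove them. Part \ref{part_gen} extends the results to extremal metrics.

\section{Links with the predictions of Donaldson and Sz\'ekelyhidi}\label{part_link}

\subsection{The boundary of the cscK cone}

Let $\mathcal{C}$ be the set of K\"ahler classes on $X$ that contain a cscK metric.

\begin{cor}\label{cor_wall}
Assume that $K_X$ is pseudo-effective, and let $\alpha$ be a K\"ahler class in the boundary of $\mathcal{C}$. Then any sequence of cscK metrics whose classes tend to $\alpha$ has a subsequence converging smoothly, on a dense Zariski open set, to a cscK metric with a cusp and with volume less than $\alpha^m$.
\end{cor}

\prf. A non-zero holomorphic vector field with a zero would make $X$ uniruled \cite{fuj}, so there is none. Hence $\mathcal C$ is open \cite{ls}, and $\alpha\notin\mathcal C$. This excludes case (i) of Theorem \ref{thm_main}, and Theorem \ref{thm_min} excludes case (iii). \cqfd

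Such classes exist. Ross \cite{ross} found products of curves of genus at least $2$ with polarizations outside $\mathcal{C}$. On these surfaces $\mathcal C$ contains $c_1(K_X)$, so it has a boundary point in the K\"ahler cone. Their automorphism groups are finite, and no reduction to an ordinary differential equation is available.

\begin{rmk}
Suppose that the limit in Corollary \ref{cor_wall} is of Poincar\'e type along a simple normal crossing divisor $D$, in a K\"ahler class $\alpha'$. Its scalar curvature is still $\sbar$, so
\[
\frac{c_1(K_X+D)\,\alpha'^{\,m-1}}{\alpha'^{\,m}}=\frac{c_1(K_X)\,\alpha^{m-1}}{\alpha^m}.
\]
By \cite{auv1}, $\sbar$ is then smaller than the mean scalar curvature of each component of $D$ in the class $\alpha'$.
\end{rmk}

\subsection{The end of the continuity path}

Fix a K\"ahler class $\alpha=[\omega_0]$, and consider Chen's path \cite{chen}:
\begin{equation}\label{eq_path}
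\scal(\varpi)-t\tr_{\varpi}\omega_0=\text{constant},\qquad \varpi\in\alpha,\quad t\geq0 .
\end{equation}
It is solvable for large $t$ \cite{has,zeng}, and solvability is an open condition on $t>0$ \cite{chen}. Let $t_*\geq0$ be the smallest number such that \eqref{eq_path} is solvable for all $t>t_*$.

\begin{cor}
Assume that $K_X$ is pseudo-effective and that $\alpha\notin\mathcal C$. Then along a sequence $t_j\searrow t_*$ the solutions of \eqref{eq_path} converge smoothly, on a dense Zariski open set, to a solution with parameter $t_*$ which has a cusp. If the K-energy of $\alpha$ is bounded below, then $t_*=0$ and the limit is cscK.
\end{cor}

\prf. There is no smooth solution on $X$ at $t_*$, by assumption if $t_*=0$ and by openness otherwise. So case (ii) holds. If the K-energy is bounded below, the twisted K-energy of \eqref{eq_path} is coercive for each $t>0$, and $t_*=0$ by \cite{cc2}. \cqfd

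\section{A barrier and a comparison metric}\label{part_barrier}

\subsection{Setting}

After rescaling we may assume that all our classes have volume $1$. In this part, $\omega$ ranges over a family of K\"ahler forms of volume $1$ which is compact in $C^\infty$, such as $\{\omega_j\}\cup\{\omega_0\}$. Constants are uniform over this family. We consider a K\"ahler metric $\varpi=\omega+dd^c\varphi$ with $\sup\varphi=0$, and we set
\[
F=\log\frac{\varpi^m}{\omega^m},\qquad \tau=\tr_\omega\varpi,\qquad \sigma=\tr_\varpi\omega,\qquad \Delta_\varpi=\tr_\varpi dd^c .
\]
Diagonalizing $\varpi$ gives
\begin{equation}\label{eq_alg}
\tau\sigma\geq1,\qquad \tau\leq\sigma^{m-1}e^{F},\qquad \sigma\leq\tau^{m-1}e^{-F}.
\end{equation}
Our only assumption on the curvature is
\begin{equation}\label{eq_S}
-\kappa\leq\scal(\varpi)\leq\kappa(1+\sigma)
\end{equation}
for a fixed $\kappa>0$. The metrics in \eqref{eq_seq} satisfy it, since the constants there are cohomological. As $\varrho(\varpi)=\varrho(\omega)-dd^cF$, we have, for a uniform $\kappa_1>0$,
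\begin{equation}\label{eq_DF}
|\Delta_\varpi F|\leq\kappa_1(1+\sigma).
\end{equation}

We shall use the following known facts.
\begin{itemize}
\item[(F1)] The $\omega$-psh functions $u$ with $\sup u=0$ form a compact subset of $L^1$. They satisfy $\int_Xe^{-a_0u}\omega^m\leq C$ for some $a_0>0$ \cite{tian1}.
\item[(F2)] If $u$ is a bounded $\omega$-psh function and $(\omega+dd^cu)^m=f\omega^m$, then the oscillation of $u$ is bounded in terms of $q$ and $\|f\|_{L^q}$, for any $q>1$ \cite{kol}.
\item[(F3)] Let $u_j\to u$ in $L^1$, with $dd^cu_j\geq-C\omega$. If $e^{-au}$ is integrable near a compact set and $a'<a$, then the $e^{-a'u_j}$ are bounded in $L^1$ near this set \cite{dk}. The function $e^{-au}$ is integrable near each point where the Lelong number of $u$ is below some $\gamma(a)>0$ (Skoda). The remaining points form a proper analytic subset (Siu); see \cite{dem}.
\item[(F4)] For $g\in C^\infty(X)$, the largest $\omega$-psh function $P\leq g$ is $C^{1,1}$. One has $\omega+dd^cg\geq0$ on $\{P=g\}$, and $(\omega+dd^cP)^m=\mathbf 1_{\{P=g\}}(\omega+dd^cg)^m$ \cite{ber,tos}.
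\item[(F5)] Let $f$ be Lipschitz, with $i\partial f\wedge\dbar f\leq\eta$ for a closed positive form $\eta$. If $\|f\|_{L^2}$ and $\int_X\eta\wedge\omega^{m-1}$ are at most $M$, then $\int_Xe^{cf^2}\omega^m\leq C$, where $c,C>0$ depend only on $M$ \cite{dmv}.
\end{itemize}

\subsection{The barrier}

For $N>0$ let $\Gamma_N=\{|F|\leq N,\ \varphi\geq-N\}$. For $t>0$ set
\[
b=1+2t,\qquad \vareps=t/\kappa_1,\qquad g_\pm=b\varphi\pm\vareps F .
\]
Since $\Delta_\varpi\varphi=m-\sigma$, inequality \eqref{eq_DF} gives
\begin{equation}\label{eq_g}
\tr_\varpi(\omega+dd^cg_\pm)\leq\sigma+b(m-\sigma)+t(1+\sigma)\leq m(1+3t)-t\sigma .
\end{equation}
The hypothesis of the next lemma is
\begin{equation}\label{eq_H}
\int_{\Gamma_N}\varpi^m>1-(1+3t)^{-m}.
\end{equation}
The right-hand side tends to $0$ with $t$. Any positive lower bound on the volume of $\Gamma_N$ therefore gives \eqref{eq_H} for some $t$.

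\begin{lem}\label{lem_barrier}
Assume \eqref{eq_S} and \eqref{eq_H}. There are smooth $\omega$-psh functions $u_\pm$ with $\sup u_\pm=0$, and a constant $C=C(\kappa,t,N)$, such that $g_\pm\geq u_\pm-C$. In particular $u=\frac12(u_++u_-)$ satisfies $-C\leq\sup u\leq0$ and
\begin{equation}\label{eq_Fu}
\mp\vareps F\leq C-u_\pm,\qquad \vareps|F|\leq C-2u .
\end{equation}
If moreover $\|e^F\|_{L^2}\leq M$, then $u\geq-C(\kappa,t,N,M)$.
\end{lem}

\prf. Let $P$ be the envelope of $g=g_\pm$. By (F4), \eqref{eq_g} and the arithmetic--geometric inequality,
\begin{equation}\label{eq_P}
(\omega+dd^cP)^m\leq(1+3t)^m\,\mathbf 1_{\{P=g\}}\,\varpi^m .
\end{equation}
The left-hand side has mass $1$, so $\{P=g\}$ has $\varpi^m$-measure at least $(1+3t)^{-m}$. By \eqref{eq_H} this set meets $\Gamma_N$, on which $|g|\leq(b+\vareps)N$. Hence $\sup P\geq-C$.

On $\Gamma_N$ we have $P\leq g\leq C$, and $\Gamma_N$ has $\omega^m$-measure at least $e^{-N}(1-(1+3t)^{-m})$. Since $P-\sup P$ is bounded in $L^1$, we also get $\sup P\leq C$.

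The function $P$ is continuous, so it is a uniform limit of smooth $\omega$-psh functions (Richberg's theorem \cite{dem}). We can thus choose $u_\pm$ with $\sup u_\pm=0$ and $|u_\pm-P|\leq C$, and then $g_\pm\geq u_\pm-C$. Inequalities \eqref{eq_Fu} follow because $\varphi$ and $u_\pm$ are nonpositive. The lower bound on $\sup u$ follows from (F1), and the last assertion from \eqref{eq_P} and (F2). \cqfd

\subsection{Two lower bounds for the volume form}

Let $a>0$ be such that the class $a[\omega]+2\pi c_1(K_X)$ is K\"ahler. By the Aubin--Yau theorem \cite{yau}, there is a K\"ahler metric
\begin{equation}\label{eq_eta}
\eta=a\omega-\varrho(\omega)+dd^c\psi\qquad\text{with}\qquad \eta^m=e^{\psi-a\varphi}\omega^m .
\end{equation}

\begin{lem}\label{lem_eta}
One has $\varrho(\eta)\geq-\eta$ and $\eta^m\leq\big(a-\frac1m\min\scal(\varpi)\big)^m\varpi^m$.
\end{lem}

\prf. Equation \eqref{eq_eta} gives $\varrho(\eta)=-\eta+a\varpi$. Therefore
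\[
\Delta_\varpi\log(\varpi^m/\eta^m)=am-\tr_\varpi\eta-\scal(\varpi).
\]
At a minimum point of $\varpi^m/\eta^m$ we get $\tr_\varpi\eta\leq am-\min\scal(\varpi)$. The arithmetic--geometric inequality gives the claimed bound at this point, hence everywhere. \cqfd

\begin{lem}\label{lem_psef}
Assume \eqref{eq_S}. Let $\psi_0\leq0$ be a quasi-psh function with $dd^c\psi_0\geq\varrho(\omega)$. Then $F\geq\psi_0-C(\kappa)$.
\end{lem}

\prf. Let $\delta=a_0/2$. By \cite{yau} there is a K\"ahler metric $\omega'=\omega+dd^c\xi$, with $\sup\xi=0$, such that $\omega'^m=c\,e^{-\delta\varphi}\omega^m$ for a constant $c$. By (F1) and (F2), $C^{-1}\leq c\leq1$ and $\xi\geq-C$.

Set $h=F+\delta\varphi-\delta\xi$. The lower semicontinuous function $h-\psi_0$ attains its minimum at a point $x$ where $\psi_0$ is finite. Up to a constant, $h$ touches $\psi_0$ from above at $x$, so $dd^ch\geq\varrho(\omega)$ at $x$. This reads $\delta\omega'\leq\delta\varpi-\varrho(\varpi)$. Taking the trace, we get $\tr_\varpi\omega'\leq m+\kappa/\delta$, hence $\omega'^m\leq C\varpi^m$ at $x$. Thus $F+\delta\varphi\geq-C$ at $x$, and so $\min(h-\psi_0)\geq-C$. It follows that $F\geq\psi_0-\delta\varphi+\delta\xi-C\geq\psi_0-C'$. \cqfd

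\section{The key propositions}\label{part_prop}

\subsection{Statements, and proof of Theorems \ref{thm_main} and \ref{thm_min}}

The first proposition is a global estimate with a weight.

\begin{prop}\label{prop_global}
Assume \eqref{eq_S} and \eqref{eq_H}, and let $u$ be as in Lemma \ref{lem_barrier}. For every $p\geq1$ there is $C_p=C_p(\kappa,t,N)$ such that
\[
\int_X(\tau+\sigma)^p\,e^{C_pu}\,\omega^m\leq C_p .
\]
\end{prop}

The second is local. For constant scalar curvature it is essentially \cite[Proposition 6.1]{cc1}. We give a proof, by the same method, because our hypothesis is weaker.

\begin{prop}\label{prop_local}
There is $p_m\geq1$ with the following property. Let $\varpi=dd^c\Phi$ be a K\"ahler metric on the unit ball $B_1\subset\C^m$, and define $\tau,\sigma$ with respect to the Euclidean metric. Assume that
\[
|\scal(\varpi)|\leq M(1+\sigma),\qquad \int_{B_1}\big(|\Phi|+(\tau+\sigma)^{p_m}\big)\,dx\leq M .
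\]
Then on $B_{1/8}$ one has $\sigma\leq C$ and $\|\Phi\|_{C^{3,\gamma}}\leq C$, where $C$ and $\gamma\in(0,1)$ depend only on $m$ and $M$.
\end{prop}

The third produces the cusp.

\begin{prop}\label{prop_cusp}
Let $\varpi_j=\omega_j+dd^c\varphi_j$ satisfy \eqref{eq_S}. Suppose that $\varpi_j$ converges locally uniformly on $\XZ$ to a K\"ahler metric $\varpi_\infty$, where $Z\subsetneq X$ is analytic, and that $V:=\int_{\XZ}\varpi_\infty^m<1$. Then there are $c,C>0$ such that, for every large $R$, some Borel set $E_R\subset\XZ$ satisfies
\[
\int_{E_R}\omega_0^m\leq Ce^{-cR^2},\qquad \int_{E_R}\varpi_\infty^m\geq e^{-CR}.
\]
\end{prop}

We first deduce the theorems. The propositions are proved in section \ref{section_prfs}.

\medskip
\prf\ \textit{of Theorem \ref{thm_main}.} Suppose that (iii) fails. Along a subsequence there is then $N_0>0$ such that $\{F_j\geq-N_0\}$ has $\omega_j^m$-measure at least $1/N_0$. The sets $\{F_j>N\}$ and $\{\varphi_j<-N\}$ have $\omega_j^m$-measure at most $e^{-N}$ and $C/N$ respectively. So, for a large fixed $N$, the set $\Gamma_N$ attached to $\varpi_j$ has $\varpi_j^m$-measure at least $e^{-N_0}/(2N_0)$. Thus \eqref{eq_H} holds for a small $t>0$ independent of $j$.

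Let $u_j$ be the functions given by Lemma \ref{lem_barrier}. We may assume that $u_j\to u_\infty$ in $L^1$, with $u_\infty$ an $\omega_0$-psh function. Let $A$ be the constant $C_{2p_m}$ of Proposition \ref{prop_global}. By (F3) there is an analytic subset $Z\subsetneq X$ such that each point of $\XZ$ lies in a coordinate ball $B$ on which $e^{-Au_j}$ is bounded in $L^1$. On such a ball,
\begin{equation}\label{eq_CS}
\Big(\int_B(\tau_j+\sigma_j)^{p_m}\omega_j^m\Big)^2\leq\int_X(\tau_j+\sigma_j)^{2p_m}e^{Au_j}\omega_j^m\cdot\int_Be^{-Au_j}\omega_j^m\leq C .
\end{equation}
By Proposition \ref{prop_local}, the $\varpi_j$ are locally uniformly positive and locally bounded in $C^{1,\gamma}$ on $\XZ$. In coordinates, equation \eqref{eq_seq} is the system
\[
\log\det(\Phi_{k\bar l})=G,\qquad \Delta_{\varpi_j}G=-\tr_{\varpi_j}\chi_j+\text{constant}.
\]
Schauder estimates, applied alternately to the two equations, bound all derivatives. A subsequence therefore converges in $C^\infty_{loc}(\XZ)$ to a K\"ahler metric $\varpi_\infty$, and $\varphi_j\to\varphi_\infty$ in the same topology. The volume $V$ of $\varpi_\infty$ lies in $(0,1]$.

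\emph{Suppose that $V=1$.} Fix $t$ so large that $4/\vareps\leq a_0$. Choose a compact subset of $\XZ$ whose $\varpi_\infty^m$-measure exceeds $1-(1+3t)^{-m}$. It is contained in $\Gamma_N$ for some $N$ independent of $j$, so \eqref{eq_H} holds with this $t$ for large $j$. By \eqref{eq_Fu} and (F1), $e^{F_j}$ is bounded in $L^2$. By the last assertion of Lemma \ref{lem_barrier}, the new functions $u_j$ are uniformly bounded. Estimate \eqref{eq_CS} then holds near every point of $X$, and we are in case (i).

\emph{Suppose that $V<1$,} and let $f=\varpi_\infty^m/\omega_0^m$. If $f$ were in $L^p(X)$ with $p>1$, Proposition \ref{prop_cusp} and H\"older's inequality would give $e^{-CR}\leq C'e^{-c(1-1/p)R^2}$ for all large $R$, which is absurd. So for each $p>1$, the set of points near which $f$ is not $L^p$ is a non-empty compact subset of $Z$. These sets decrease as $p\searrow1$, hence they have a common point. Thus $\varpi_\infty$ has a cusp, and we are in case (ii). \cqfd

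\prf\ \textit{of Theorem \ref{thm_min}.} (a) Since $K_X$ is pseudo-effective, there is a quasi-psh function $\psi_0$ with $dd^c\psi_0\geq\varrho(\omega_0)$. The function $\psi_0-\log(\omega_j^m/\omega_0^m)-C$ satisfies the hypothesis of Lemma \ref{lem_psef} for $\omega=\omega_j$. The claim follows after subtracting a constant from $\psi_0$.

(b) Let $0<a<c_\infty$. The class $a\alpha+2\pi c_1(K_X)$ is K\"ahler, so \eqref{eq_eta} defines metrics $\eta_j$ with potentials $\psi_j$. Since $\int_Xe^{\psi_j}\omega_j^m\leq\int_X\eta_j^m\leq C$, we have $\sup\psi_j\leq C$. By (F3), the density of $\eta_j^m$ is bounded in $L^q$ for some $q>1$. By (F2) the oscillation of $\psi_j$ is bounded. The total mass of $\eta_j^m$ is bounded below, so $|\psi_j|\leq C$. Lemma \ref{lem_eta} now gives $\varpi_j^m\geq C^{-1}e^{-a\varphi_j}\omega_j^m$, and the first inequality follows.

The $L^q$ bound also shows that no mass of $\eta_j^m$ concentrates on $Z$. Integrating the inequality of Lemma \ref{lem_eta} over large compact subsets of $\XZ$ thus gives the second inequality. If $c_\infty$ were infinite, we could divide that inequality by $a^m$ and let $a\to\infty$. This would give $\int_{\XZ}\varpi_\infty^m\geq\alpha^m$, contradicting (ii). \cqfd

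\subsection{Proofs of Propositions \ref{prop_global}, \ref{prop_local} and \ref{prop_cusp}}\label{section_prfs}

\subsubsection{Proof of Proposition \ref{prop_global}}

The integration by parts below is that of Chen and Cheng \cite{cc1,cc2}. What is new is the weight
\[
H=g_+-u_+-\tfrac t2u_- .
\]
Constants $C$ depend on $\kappa,t,N$. By \eqref{eq_g} and the inequalities $\omega+dd^cu_\pm\geq0$,
\begin{equation}\label{eq_DH}
\Delta_\varpi H\leq m(1+3t)-\tfrac t2\sigma .
\end{equation}
Lemma \ref{lem_barrier} gives $H\geq-C-\frac t2u_-$ and $g_+\leq\vareps F\leq C-u_-$. Hence
\begin{equation}\label{eq_Hbd}
\tfrac{t\vareps}{2}\max(F,0)-C\leq H\leq C(1-u).
\end{equation}

Let $A\geq(p+1)/\vareps$ be a large constant, and set $v=\tau e^{-AH}$. The Aubin--Yau inequality \cite{yau}, together with $1/\tau\leq\sigma$, gives
\[
\Delta_\varpi\log\tau\geq\frac{\Delta_\omega F}{\tau}-C\sigma .
\]
Put $W=AH-F=(A\vareps-1)F+Ab\varphi-A(u_++\frac t2u_-)$. Since $\Delta_\omega\varphi\leq\tau$ and $\Delta_\omega u_\pm\geq-m$, and since $A/(A\vareps-1)\leq2/\vareps$, we have
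\[
\Delta_\omega F\geq\frac{\Delta_\omega W}{A\vareps-1}-C(\tau+1),
\]
with $C$ independent of $A$. Combining these two inequalities with \eqref{eq_DH}, we obtain, for $A$ large,
\begin{equation}\label{eq_logv}
\Delta_\varpi\log v\geq\frac{\Delta_\omega W}{(A\vareps-1)\,\tau}+\sigma-CA .
\end{equation}

Integrate \eqref{eq_logv} against $v^p\varpi^m$. The left-hand side gives $-pI$, where
\[
I=\int_Xv^p|\partial\log v|^2_\varpi\,\varpi^m .
\]
For the first term on the right, note that $v^p\tau^{-1}\varpi^m=v^{p-1}e^{-W}\omega^m$. Then
\begin{align*}
\int_Xv^{p-1}e^{-W}\Delta_\omega W\,\omega^m
&=\int_Xv^{p-1}e^{-W}\big(|\partial W|_\omega^2-(p-1)\Rea\langle\partial\log v,\partial W\rangle_\omega\big)\,\omega^m\\
&\geq-\frac{(p-1)^2}{4}\int_Xv^{p-1}e^{-W}|\partial\log v|_\omega^2\,\omega^m\ \geq\ -\frac{(p-1)^2}{4}\,I ,
\end{align*}
because $|\cdot|_\omega^2\leq\tau|\cdot|^2_\varpi$ on $(1,0)$-forms. As $A\vareps-1\geq p$, this term is absorbed by $pI$. We are left with
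\[
\int_Xv^p\sigma\,\varpi^m\leq CA\int_Xv^p\varpi^m .
\]
Consequently the set $\{\sigma\leq2CA\}$ carries at least half of $\int_Xv^p\varpi^m$. On this set \eqref{eq_alg} gives $v\leq(2CA)^{m-1}e^{F-AH}$. By \eqref{eq_Hbd} the right-hand side is bounded as soon as $At\vareps\geq2$. Fixing such an $A$, we obtain
\[
\int_X\tau^pe^{F-pAH}\omega^m=\int_Xv^p\varpi^m\leq C_p .
\]
By \eqref{eq_Fu} and \eqref{eq_Hbd}, $F-pAH\geq-C_p(1-u)$. This proves the estimate for $\tau$. The estimate for $\sigma$ follows from it, by \eqref{eq_alg} and \eqref{eq_Fu}. \cqfd

\subsubsection{Proof of Proposition \ref{prop_local}}

Let $G=\log\det(\Phi_{k\bar l})$, so that $\varrho(\varpi)=-dd^cG$ and $f:=\Delta_\varpi G=-\scal(\varpi)$. Let $\Lambda=2+\tau+\sigma$. Then $e^{\pm G}\leq\Lambda^m$ and $|f|\leq M\Lambda$. Below, $k$ denotes exponents depending only on $m$. Norms are taken with respect to $\varpi$, unless they carry the index $e$ for the Euclidean metric.

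\medskip
\noindent\textit{A differential inequality.} In a unitary frame, Bochner's formula reads
\[
\Delta_\varpi|\partial G|^2=\textstyle\sum|G_{il}|^2+\sum|G_{i\bar l}|^2-\sum G_{i\bar l}G_{l}G_{\bar i}+2\Rea\langle\partial f,\partial G\rangle .
\]
On the other hand,
\[
\Rea\langle\partial|\partial G|^2,\partial G\rangle=\textstyle\Rea\sum G_{il}G_{\bar i}G_{\bar l}+\sum G_{i\bar l}G_lG_{\bar i}.
\]
The terms $\sum G_{i\bar l}G_lG_{\bar i}$ cancel in $\Delta_\varpi(e^{G/2}|\partial G|^2)$, and we find
\[
e^{-G/2}\Delta_\varpi\big(e^{G/2}|\partial G|^2\big)=\textstyle\sum\big|G_{il}+\frac12G_iG_l\big|^2+|dd^cG|^2+2\Rea\langle\partial f,\partial G\rangle+\frac f2|\partial G|^2 .
\]
Differentiating the definition of $G$ twice gives
\[
\Delta_\varpi\tau\geq\Delta_eG\geq-\tau|dd^cG|\geq-e^{G/2}|dd^cG|^2-\tfrac14\tau^2e^{-G/2}.
\]
Therefore $w=1+\tau+e^{G/2}|\partial G|^2$ satisfies
\begin{equation}\label{eq_w}
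\Delta_\varpi w\geq2e^{G/2}\Rea\langle\partial f,\partial G\rangle-C\Lambda^kw .
\end{equation}

\noindent\textit{Iteration.} Let $q\geq1$, and let $\zeta$ be a cut-off function in $B_1$. Integrate \eqref{eq_w} against $\zeta^2w^q\varpi^m$, and integrate by parts so that $f$ is no longer differentiated. The term containing $f$ is then bounded by the integral of
\[
2|f|\,e^{G/2}\Big(\zeta^2w^q\big(|f|+\tfrac12|\partial G|^2\big)+q\zeta^2w^{q-1}|\partial w||\partial G|+2\zeta w^q|\partial\zeta||\partial G|\Big).
\]
We have $e^{G/2}|\partial G|^2\leq w$ and $e^{G/2}|\partial G|\leq\Lambda^kw$. Young's inequality thus gives
\[
\int\zeta^2w^{q-1}|\partial w|^2\,\varpi^m\leq C\int(\zeta^2+|d\zeta|_e^2)\,\Lambda^kw^{q+1}\,dx ,
\]
with $C$ independent of $q$. Setting $y=w^{(q+1)/2}$, we deduce
\[
\int\Lambda^{-k}|d(\zeta y)|^2_e\,dx\leq Cq^2\int(\zeta^2+|d\zeta|_e^2)\,\Lambda^ky^2\,dx .
\]
Choose $r<2$ such that $r^*=\frac{2mr}{2m-r}>2$, and choose $r_1\in(2,r^*)$. If $p_m$ is large enough, the inequalities of Sobolev and H\"older give
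\[
\|\zeta y\|_{L^{r^*}}\leq C\|d(\zeta y)\|_{L^r}\leq Cq\,\big\|(\zeta+|d\zeta|_e)\,y\big\|_{L^{r_1}} .
\]
Moser's iteration, followed by the usual interpolation argument which lowers the exponent, yields
\[
\sup_{B_{1/2}}w\leq C\Big(\int_{B_{3/4}}w^{1/2}dx\Big)^2 .
\]
To bound this integral, we integrate $\Delta_\varpi G=f$ against $\zeta^2G\,\varpi^m$. This gives $\int_{B_{3/4}}|\partial G|^2e^Gdx\leq C\int_{B_1}\Lambda^kdx$. By the Cauchy--Schwarz inequality, $\int_{B_{3/4}}w^{1/2}dx\leq C$. Hence $w\leq C$ on $B_{1/2}$.

\medskip
\noindent\textit{Conclusion.} On $B_{1/2}$ we now have $\tau\leq C$ and $|d(e^{G/4})|_e^2\leq C\tau w\leq C$. Let $\delta$ be the value of $e^{G/4}$ at a point of $B_{1/4}$, and suppose that $\delta\leq1/4$. Then $e^{G/4}\leq C\delta$ on the ball of radius $\delta$ around this point. Therefore
\[
C\geq\int_{B_1}e^{-mG}dx\geq C^{-1}\delta^{-2m}.
\]
So $G$ is bounded below on $B_{1/4}$. On this ball $\varpi$ is uniformly equivalent to the Euclidean metric, $G$ is uniformly Lipschitz, and $f$ is bounded.

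The function $\Phi$ is bounded in $L^1$ and has bounded Laplacian, so it is locally bounded. By \cite{wang} it is locally bounded in $C^{2,\gamma}$. The $L^p$ theory for $\Delta_\varpi G=f$ then bounds $G$ in $C^{1,\gamma}$. Schauder estimates for the differentiated Monge--Amp\`ere equation bound $\Phi$ in $C^{3,\gamma}(B_{1/8})$. \cqfd

\subsubsection{Proof of Proposition \ref{prop_cusp}}

Choose $C_0$ with $\varrho(\omega_j)\leq C_0\omega_j$ for all $j$. Since $0<V<1$, we can fix $a>C_0$ so large that
\[
(a-C_0)^m>(a+\kappa/m)^m\max(V,\,1-V/2).
\]
Let $\eta_j$ be the metric \eqref{eq_eta} attached to $\varpi_j$, and let $\mu_j$ be the measure $\eta_j^m$. The total mass of $\mu_j$ is bounded, and is at least $(a-C_0)^m$. By Lemma \ref{lem_eta},
\begin{equation}\label{eq_mu}
\varrho(\eta_j)\geq-\eta_j,\qquad \mu_j\leq(a+\kappa/m)^m\varpi_j^m .
\end{equation}
Fix a compact set $Q_0\subset\XZ$ with $\int_{Q_0}\varpi_\infty^m>V/2$. By the choice of $a$, there is $c_0>0$ such that, for every compact $Q\subset\XZ$,
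\begin{equation}\label{eq_two}
\mu_j(Q_0)\geq2c_0\qquad\text{and}\qquad\mu_j(X\backslash Q)\geq2c_0\qquad\text{for $j$ large.}
\end{equation}

\medskip
\noindent\textit{Step 1: far points have small Lebesgue measure.} Let $d_j$ be the distance of $\eta_j$. We bound $d_j$ by the lengths of straight segments in coordinate balls, and we chain finitely many such balls. This gives
\[
\iint_{X\times X} d_j(x,y)^2\,\omega_0^m(x)\,\omega_0^m(y)\leq C\int_X\eta_j\wedge\omega_0^{m-1}\leq C'.
\]
So there is a point $x_j$ such that $d_j(x_j,\cdot)$ is bounded in $L^2(\omega_0^m)$. This function is $1$-Lipschitz for $\eta_j$, hence (F5) applies to it. Denoting by $B_j(R)$ the $\eta_j$-ball of radius $R$ centred at $x_j$, we get
\begin{equation}\label{eq_far}
\int_{X\backslash B_j(R)}\omega_0^m\leq Ce^{-cR^2}.
\end{equation}
On $Q_0$ we have $\mu_j\leq C\omega_0^m$, by \eqref{eq_mu}. So there is $R_0$ such that $\mu_j(Q_0\cap B_j(R_0))\geq c_0$ for $j$ large.

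\medskip
\noindent\textit{Step 2: no volume is lost at bounded distance.} We claim that, given $R\geq R_0$ and $\delta>0$, there is a compact set $Q\subset\XZ$ such that
\begin{equation}\label{eq_claim}
\mu_j\big(B_j(R)\backslash Q\big)\leq\delta\qquad\text{for $j$ large.}
\end{equation}
Let $\ell\leq0$ be a quasi-psh function which is smooth on $\XZ$ and tends to $-\infty$ along $Z$ \cite{dem}. Say $dd^c\ell\geq-C\omega_0$. For $L>0$ set
\[
\ell_L=\max(\ell,-2L),\qquad h=\max(0,\,-\ell_L/L-1).
\]
Then $h=0$ on $Q_0$ if $L$ is large, and $h=1$ outside the compact set $Q=\{\ell\geq-2L\}$. By Stokes' theorem,
\[
\int_Xi\partial h\wedge\dbar h\wedge\eta_j^{m-1}\leq\frac1{L^2}\int_X(-\ell_L)\,(C\omega_0+dd^c\ell_L)\wedge\eta_j^{m-1}\leq\frac{C'}{L}.
\]
Let $\bar h$ be the $\mu_j$-average of $h$ over $B_j(R)$. The Ricci curvature of $\eta_j$ is bounded below, so Buser's Poincar\'e inequality \cite{bus} gives
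\[
\int_{B_j(R)}|h-\bar h|^2\,d\mu_j\leq C(R)/L .
\]
The function $h$ vanishes on a subset of $B_j(R)$ of measure at least $c_0$, hence $\bar h^2\leq C(R)/(c_0L)$. Thus $\int_{B_j(R)}h^2d\mu_j\leq C'(R)/L$, and \eqref{eq_claim} follows by taking $L$ large.

\medskip
\noindent\textit{Step 3: volume comparison.} Fix a large $R$. By \eqref{eq_claim} with $\delta=c_0$ and by \eqref{eq_two}, the ball $B_j(R)$ is not all of $X$ when $j$ is large. As $X$ is connected, there is a point $y_j$ with $d_j(x_j,y_j)=R$. Let $B'_j$ be the $\eta_j$-ball of radius $1$ centred at $y_j$. The ball of radius $R+R_0$ centred at $y_j$ contains $B_j(R_0)$. The Bishop--Gromov inequality therefore gives
\[
\mu_j(B'_j)\geq2e^{-C_1R},
\]
with $C_1$ independent of $j$ and $R$.

Apply \eqref{eq_claim} with radius $R+1$ and $\delta=e^{-C_1R}$. We obtain a compact set $Q\subset\XZ$ such that $\mu_j(B'_j\cap Q)\geq e^{-C_1R}$ for $j$ large. Take $j$ so large that, in addition, $\varpi_j^m\leq2\varpi_\infty^m$ on $Q$, and set $E_R=B'_j\cap Q$. By \eqref{eq_mu},
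\[
\int_{E_R}\varpi_\infty^m\geq\tfrac12(a+\kappa/m)^{-m}e^{-C_1R}.
\]
Finally $E_R$ is disjoint from $B_j(R-1)$, so \eqref{eq_far} gives $\int_{E_R}\omega_0^m\leq Ce^{-c(R-1)^2}$. The proposition follows after adjusting the constants. \cqfd

\section{Generalization: bounded scalar curvature and extremal metrics}\label{part_gen}

In the proofs of Theorems \ref{thm_main} and \ref{thm_min}(a), equation \eqref{eq_seq} was used in two places only: to obtain \eqref{eq_S}, and to pass from $C^{1,\gamma}$ bounds to bounds of all orders. This leads to the following statement.

\begin{thm}\label{thm_gen}
Let $\varpi_j$ be K\"ahler metrics on $X$ whose classes converge to a K\"ahler class, and whose scalar curvatures are uniformly bounded. Then the alternative of Theorem \ref{thm_main} holds, with $C^1$ convergence in place of $C^\infty$ convergence, and case (iii) does not occur if $K_X$ is pseudo-effective.

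If the $\varpi_j$ are extremal, the bound on the scalar curvature is automatic, the convergence is smooth, and the limit is extremal.
\end{thm}

\prf. Only the extremal case remains to be discussed. After an automorphism, which does not change $\sup|\scal(\varpi_j)|$, the metric $\varpi_j$ is invariant under a fixed maximal compact torus. Its extremal vector field then depends only on the class, and does so continuously. The same is true of the range of the Hamiltonian $\scal(\varpi_j)$ of this field \cite{fm}. Hence the scalar curvatures are uniformly bounded.

Now work in a coordinate ball on which the $\varpi_j$ are uniformly positive and bounded in $C^{1,\gamma}$. The coefficients $g^{k\bar l}\partial_{\bar l}\scal(\varpi_j)$ of the extremal field are holomorphic. Integrating them against a radial cut-off function, and integrating by parts, shows that they are locally bounded. So they are locally bounded with all their derivatives. Thus $d\,\scal(\varpi_j)$ has the same regularity as $\varpi_j$, and the Schauder estimates can be iterated as before. \cqfd

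The extremal condition is invariant under automorphisms, so Theorem \ref{thm_gen} also applies to $\gamma_j^*\varpi_j$ for any sequence $\gamma_j\in\operatorname{Aut}_0(X)$. Different sequences can reveal different limits.

Suppose in particular that $X$ is toric, that the $\varpi_j$ are invariant extremal metrics, and that the $\gamma_j$ lie in the complex torus. The envelopes in Lemma \ref{lem_barrier} are then invariant under the compact torus, and so are the functions $u_\pm$ after averaging. Hence $Z$ is a union of orbit closures and misses the open orbit. Consequently, whenever the translated volume densities do not tend to zero in measure, a subsequence of the translated metrics converges smoothly on the whole open orbit to an extremal metric. These limits are the candidates for the non-collapsed pieces of Donaldson's decomposition, in every dimension. Their completeness is not addressed here.

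\end{document}
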